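\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,hyperref}
\usepackage[UKenglish]{babel}

\newcommand{\YES}{\textsc{Yes}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\Qconv}{\mathscr{Q}_{\mathrm{conv}}}
\newcommand{\Zaff}{\mathscr{Z}_{\mathrm{aff}}}
\newcommand{\MBA}{\mathscr{M}_{\mathrm{BA}}}
\newcommand{\freeO}{\mathbb{F}_{\sO}}
\newcommand{\freeM}{\mathbb{F}_{\sM}}
\DeclareMathOperator{\Test}{Test}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\PCSP}{PCSP}
\DeclareMathOperator{\BW}{BW}
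\DeclareMathOperator{\SA}{SA}
\DeclareMathOperator{\AIP}{AIP}
\DeclareMathOperator{\BLP}{BLP}
\DeclareMathOperator{\BA}{BA}
\DeclareMathOperator{\SDP}{SDP}
\DeclareMathOperator{\SoS}{SoS}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ar}{ar}
\DeclareMathOperator{\dec}{dec}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{Collapse and Undecidability\\ in Hierarchies of Minion Tests for PCSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Ciardo and \v{Z}ivn\'y described five hierarchies of relaxations for Promise Constraint Satisfaction Problems as hierarchies of minion tests. We study which templates $(\A,\B)$ these hierarchies solve. When $\A$ has at most three elements, we prove that the bounded-width hierarchy collapses: Its whole power is captured by a single locally finite minion, whose elements are linear orders on power sets. For these templates, bounded width is therefore decidable, and it implies solvability by the basic SDP relaxation. In contrast, for the Sherali--Adams, affine, Sum-of-Squares, and ``LP + affine'' hierarchies, we prove that solvability by any fixed level, or by some level, is undecidable already for one fixed three-element structure $\A$. In fact, no algorithm separates the templates solved by both the basic LP and the basic affine relaxation from those that are NP-hard and fool all five hierarchies. In particular, tractability of finite PCSPs is undecidable unless $\mathrm{P}=\mathrm{NP}$.
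\end{abstract}

\section{Introduction}

What does one gain by climbing a hierarchy of relaxations? For finite constraint satisfaction problems (CSPs) and the bounded-width hierarchy, the answer is known. The CSPs solved by some level have a decidable algebraic description~\cite{BK14,Bul09}, they are all solved by one of the first levels~\cite{Bar16}, and they are also solved by the basic semidefinite programming relaxation~\cite{BK16}.

The proofs of these facts compose polymorphisms, so they do not apply to \emph{promise} CSPs. In the problem $\PCSP(\A,\B)$, one has to tell instances that map homomorphically to $\A$ from instances that do not even map to $\B$~\cite{BBKO21}. The polymorphisms of such a problem form only a \emph{minion}, and parts of the classical picture fail. For example, Atserias and Dalmau~\cite{AD22} showed that weak near-unanimity polymorphisms of all large arities are necessary for bounded width, but no longer sufficient. Characterising the PCSPs of bounded width, and those solved by some level of the Sherali--Adams hierarchy, are open problems listed by Dalmau and Opr\v{s}al~\cite[Section~6]{DO24}.

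Ciardo and \v{Z}ivn\'y~\cite{CZ} associated with every minion $\sM$ a test $\Test_\sM$ and a hierarchy $\Test_\sM^k$ refining it. Their main theorem~\cite[Theorem~25]{CZ} states that five hierarchies arise in this way: bounded width ($\BW^k$), Sherali--Adams ($\SA^k$), affine integer programming ($\AIP^k$), Sum-of-Squares ($\SoS^k$), and the combined LP and affine hierarchy ($\BA^k$). That theorem describes the \emph{instances} accepted by a level. Barto, Hadek, and Zhuk~\cite{BHZ26} went on to describe the \emph{templates} solved by a level, by constructing a minion for each level of each minion relaxation (with a slightly different way of counting levels). These results give one condition per level. They do not say whether the conditions differ, or whether they can be checked.

\paragraph{Contributions}
We introduce a minion $\sO$ that has finitely many elements of each arity (Definition~\ref{defn_O}). Our first result is that, on domains of size at most three, the single test $\Test_\sO$ solves exactly the same templates as the entire bounded-width hierarchy. Neither the size of $\B$ nor the arities are restricted.

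\begin{thm}\label{thm_collapse}
Let $(\A,\B)$ be a $\PCSP$ template of maximum arity $r$ with $|A|\leq 3$. The following are equivalent:
\begin{enumerate}
\item[$(i)$] $\BW^k$ solves $\PCSP(\A,\B)$ for some $k\in\N$;
\item[$(ii)$] $\BW^{r+1}$ solves $\PCSP(\A,\B)$;
\item[$(iii)$] $\sO\to\Pol(\A,\B)$.
\end{enumerate}
These conditions are decidable, and they imply that $\SDP$ solves $\PCSP(\A,\B)$.
\end{thm}

Condition $(iii)$ asks for a homomorphism to $\B$ from an explicit structure with at most $21$ elements. The level $r+1$ cannot be replaced by $r$, as graph $2$-colouring shows. We expect the theorem to hold without the assumption $|A|\leq3$, but we have not proved this. The assumption is needed only for the implication $(i)\Rightarrow(iii)$; see Remark~\ref{rem_general}.

Our second result shows that none of the other four hierarchies has an effective description, even on the same class of templates.

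\begin{thm}\label{thm_tiling}
There are a three-element structure $\A$ and an algorithm that turns a finite set $\Gamma$ of tiles into a $\PCSP$ template $(\A,\B_\Gamma)$ with the following properties.
\begin{enumerate}
\item[$(i)$] If $\Gamma$ tiles the plane, then both $\BLP$ and $\AIP$ solve $\PCSP(\A,\B_\Gamma)$.
\item[$(ii)$] Otherwise, $\PCSP(\A,\B_\Gamma)$ is NP-hard, and it is not solved by $\BW^k$, $\SA^k$, $\AIP^k$, $\SoS^k$, or $\BA^k$ for any $k\in\N$.
\end{enumerate}
\end{thm}

Whether $\Gamma$ tiles the plane is undecidable~\cite{Ber66}, so we obtain the following.

\begin{cor}\label{cor_undecidable}
For templates with $|A|=3$, each of the following properties is undecidable:
\begin{itemize}
\item solvability by any one fixed level of $\SA$, $\AIP$, $\SoS$, or $\BA$, or by $\SDP$;
\item solvability by some level of any one of these four hierarchies;
\item assuming $\mathrm{P}\neq\mathrm{NP}$, solvability in polynomial time, and NP-hardness.
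\end{itemize}
\end{cor}

Thus, for $|A|\leq 3$, bounded width is the only one of the five hierarchies whose power is decidable.

\paragraph{Related work}
The result closest to Theorem~\ref{thm_tiling} is due to Larrauri~\cite{Lar25}, who proved that solvability by the base relaxations $\BLP$, $\AIP$, and $\BA$ is undecidable. We take from that work the idea of encoding tilings in the minions of these relaxations. What we add is control over \emph{all} polymorphisms when no tiling exists, which yields hardness and lower bounds for all levels. As reported in~\cite{BHZ26}, Opr\v{s}al observed that the version of $\AIP^k$ used in~\cite{CZ} collapses to its first level. Hence, the $\AIP$ part of Corollary~\ref{cor_undecidable} is essentially already in~\cite{Lar25}.

The proof of Theorem~\ref{thm_collapse} belongs to the line of arguments that fool local consistency with sparse instances~\cite{FV98,AD22,CZ24}. Our instances come from the partite construction of Ne\v{s}et\v{r}il and R\"odl~\cite{NR81} and the girth Ramsey theorem of Reiher and R\"odl~\cite{RR}. The idea of ordering subsets of domains is suggested by the work of Barto and Kozik on Prague instances and SDP rounding~\cite{BK16}. Recording one consistency run for each pinned value, as we do in Proposition~\ref{prop_BW_to_O}, is a device from~\cite{CZ23}.

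\paragraph{Organisation}
Section~\ref{sec_prelims} fixes the terminology. Section~\ref{sec_minion} defines $\sO$ and compares it with $\BW^{r+1}$ and $\SDP$. Section~\ref{sec_blocks} constructs the sparse systems that are used in Section~\ref{sec_proof_collapse} to prove Theorem~\ref{thm_collapse}. Sections~\ref{sec_tiling} and~\ref{sec_proof_tiling}, which can be read independently of Sections~\ref{sec_minion}--\ref{sec_proof_collapse}, prove Theorem~\ref{thm_tiling}.

\section{Preliminaries}\label{sec_prelims}

\paragraph{Notation}
We write $[n]=\{1,\dots,n\}$. For a tuple $\bx$ and a tuple of indices $\bi=(i_1,\dots,i_k)$, we write $\bx_\bi=(x_{i_1},\dots,x_{i_k})$. A hypergraph is \emph{linear} if any two distinct edges share at most one vertex.

\subsection{Promise CSPs}

A \emph{template} is a pair $(\A,\B)$ of finite structures in the same finite signature $\sigma$ such that there is a homomorphism $\A\to\B$. The problem $\PCSP(\A,\B)$ is to distinguish finite structures $\X$ with $\X\to\A$ from those with $\X\not\to\B$. A test \emph{solves} it if it accepts all of the former and none of the latter.

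A \emph{minion} $\sM$ assigns a nonempty set $\sM^{(L)}$ to each nonempty finite set $L$, and a map $M\mapsto M_{/\pi}$ from $\sM^{(L)}$ to $\sM^{(L')}$ to each $\pi:L\to L'$, in a way that respects identities and composition. A \emph{minion homomorphism} is a family of maps commuting with these minor operations. The homomorphisms $f:\A^L\to\B$ form the minion $\Pol(\A,\B)$ of \emph{polymorphisms}, where $f_{/\pi}(x)=f(x\circ\pi)$.

The \emph{free structure} $\freeM(\A)$ has domain $\sM^{(A)}$. Its relation $R$ consists of the tuples $(Q_{/\pi_1},\dots,Q_{/\pi_{\ar(R)}})$ with $Q\in\sM^{(R^\A)}$, where $\pi_i:R^\A\to A$ is the $i$-th projection. The test $\Test_\sM$ accepts $\X$ if $\X\to\freeM(\A)$. By~\cite[Proposition~9]{CZ} and its proof (see also~\cite[Lemma~4.4]{BBKO21}),
\begin{equation}\label{eqn_free}
\Test_\sM\text{ solves }\PCSP(\A,\B)\iff\freeM(\A)\to\B\iff\sM\to\Pol(\A,\B).
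\end{equation}

\subsection{Relaxations and hierarchies}

We use four minions of matrices with rows indexed by $L$; in each of them, a minor adds up the rows in each fibre of $\pi$. The minions $\Qconv$ and $\Zaff$ consist of the nonnegative rational vectors and of the integer vectors, respectively, whose entries sum to $1$. The minion $\MBA$ consists of the pairs of one vector of each of these two sorts such that the support of the first contains that of the second. The minion $\sS$ consists of the real matrices with countably many columns, finitely many of them nonzero, whose rows are pairwise orthogonal and have squared norms summing to $1$. Their tests are $\BLP$, $\AIP$, $\BA$, and $\SDP$, respectively~\cite{BBKO21,BGWZ20,BGS23,CZ}.

The test $\BW^k$ accepts $\X$ if there is a nonempty family $\cF$ of partial homomorphisms from $\X$ to $\A$, with domains of size at most $k$, that is closed under restrictions and in which every $f$ extends to every superset of $\dom(f)$ of size at most $k$.

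To define $\Test_\sM^k$, first add the full $k$-ary relation to both $\X$ and $\A$. The test accepts if there is a map $\xi:X^k\to\sM^{(A^k)}$ such that, for each symbol $R$ and each $\bx\in R^\X$, some $Q\in\sM^{(R^\A)}$ satisfies
\begin{equation}\label{eqn_level}
\xi(\bx_\bi)=Q_{/\pi_\bi}\quad\text{for all }\bi\in[\ar(R)]^k,\qquad\text{where }\pi_\bi(\ba)=\ba_\bi.
\end{equation}
When $k$ is at least the maximum arity, the tests $\SA^k$, $\AIP^k$, $\BA^k$, and $\SoS^k$ equal $\Test^k_\sM$ for $\sM=\Qconv,\Zaff,\MBA,\sS$, respectively~\cite[Theorem~25]{CZ}.

We also use the following standard comparisons. An instance accepted by a level of a hierarchy is accepted by all lower levels. An instance accepted by $\BA^k$, for $k$ at least the maximum arity, is accepted by $\SA^k$, $\AIP^k$, and $\BW^k$. An instance accepted by $\SDP$, $\SA^k$, $\SoS^k$, or $\BA^k$ is accepted by $\BLP$, and one accepted by $\AIP^k$ is accepted by $\AIP$.

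\section{A minion for bounded width}\label{sec_minion}

\begin{defn}\label{defn_O}
A \emph{ranking} is a pair $(Z,<)$, where $Z$ is a nonempty finite set and $<$ is a linear order on the subsets of $Z$ such that
\[
\text{(O1)}\;\; S\subsetneq T\;\Rightarrow\;S<T,\qquad\qquad
\text{(O2)}\;\; S<T\;\Rightarrow\;Z\setminus T<Z\setminus S.
\]
Let $\sO^{(L)}$ be the set of rankings $(Z,<)$ with $Z\subseteq L$. For $\pi:L\to L'$, let $(Z,<)_{/\pi}=(\pi(Z),<')$, where $S<'T$ if $Z\cap\pi^{-1}(S)<Z\cap\pi^{-1}(T)$.
\end{defn}

The map $S\mapsto Z\cap\pi^{-1}(S)$ embeds the Boolean algebra of subsets of $\pi(Z)$ into that of $Z$, and these embeddings compose. Hence, $\sO$ is a minion. Sets of size $1$, $2$, and $3$ have $1$, $2$, and $12$ rankings, respectively. Thus, $\freeO(\A)$ has $4$ elements if $|A|=2$, and $21$ elements if $|A|=3$.

\begin{example}
Let $\A$ be the Boolean structure with the relation $Z=\{100,010,001\}$. Take a ranking $Q$ of $Z$ in which all singletons precede all pairs. Each $Q_{/\pi_i}$ is the ranking of $\{0,1\}$ with $\{1\}<\{0\}$, so $\freeO(\A)$ contains a constant tuple. Theorem~\ref{thm_collapse} thus recovers the result of~\cite{AD22} that ``1-in-3 vs.\ not-all-equal'' does not have bounded width.
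\end{example}

The next two propositions hold for domains of any size.

\begin{prop}\label{prop_BW_to_O}
Let $r$ be the maximum arity in $\sigma$. If $\BW^{r+1}(\X,\A)=\YES$, then $\X\to\freeO(\A)$.
\end{prop}
\begin{proof}
Let $\cF$ witness acceptance, and let $g_1,\dots,g_N$ be its members with one-element domains. For $W\subseteq X$ with $1\leq|W|\leq r$ and $j\in[N]$, set
\begin{align*}
Z_W&=\{f\in\cF:\dom(f)=W\},\\
Z_W^j&=\{f|_W: f\in\cF,\ \dom(f)=W\cup\dom(g_j),\ f\text{ extends }g_j\}.
\end{align*}
The extension and restriction properties give $\emptyset\neq Z^j_W\subseteq Z_W$. For $S\subseteq Z_W$, define $\theta(S)\in\{-1,0,1\}^N$ by letting its $j$-th entry be $1$ if $Z_W^j\subseteq S$, $-1$ if $Z_W^j\cap S=\emptyset$, and $0$ otherwise. The map $\theta$ is entrywise monotone, and $\theta(Z_W\setminus S)=-\theta(S)$. Order the subsets of $Z_W$ lexicographically by $\theta$, and break ties by the lexicographic order of their indicator vectors with respect to a fixed enumeration of $Z_W$. This gives a ranking $Q_W$.

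Take $x\in W$. The map $\theta$ is injective on the subsets of $Z_{\{x\}}$. Indeed, if $g_j\in S\setminus T$, then $Z^j_{\{x\}}=\{g_j\}$, so the $j$-th entries of $\theta(S)$ and $\theta(T)$ differ. By the extension property, the restriction map $\rho:Z_W\to Z_{\{x\}}$ is onto, and it maps each $Z_W^j$ onto $Z^j_{\{x\}}$. Hence, $\theta(\rho^{-1}(S))=\theta(S)$ for all $S\subseteq Z_{\{x\}}$. No ties occur among these preimages, so $(Q_W)_{/\rho}=Q_{\{x\}}$.

Identify $Z_{\{x\}}$ with a subset of $A$, and map $x$ to $Q_{\{x\}}\in\sO^{(A)}$. Let $\bx\in R^\X$ have set of entries $W$. The map $f\mapsto f(\bx)$ sends $Z_W$ into $R^\A$. The corresponding minor $Q$ of $Q_W$ satisfies $Q_{/\pi_i}=Q_{\{x_i\}}$ for each $i$, so we have defined a homomorphism.
\end{proof}

\begin{prop}\label{prop_S_to_O}
$\sS\to\sO$.
\end{prop}
\begin{proof}
Given $M\in\sS^{(L)}$, let $Z$ index its nonzero rows, and let $v_S$ be the sum of the rows indexed by $S\subseteq Z$. By orthogonality, the map $S\mapsto(\|v_S\|^2,v_S)$ is injective and additive over disjoint unions, and its first coordinate is strictly monotone. Comparing its values lexicographically therefore gives a ranking. The nonzero rows of $M_{/\pi}$ are indexed by $\pi(Z)$, and those indexed by $S\subseteq\pi(Z)$ sum to $v_{Z\cap\pi^{-1}(S)}$. Hence, the construction preserves minors.
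\end{proof}

\section{Systems of blocks}\label{sec_blocks}

In this section, we view rankings as Boolean constraints and glue many of them together. The result will be locally consistent, and yet every colouring of it will be uniform on some of the constraints.

Let $(Z,<)$ be a ranking. Call $S\subseteq Z$ \emph{small} if $\emptyset\neq S<Z\setminus S$, and let $V(Z)$ be the set of small sets, ordered by $<$. Each partition of $Z$ into two classes has exactly one small class. A partition into three classes $P_1<P_2<P_3$ has three coarsenings into two classes. Their small classes are
\[
P_1<P_2<\min(P_3,P_1\cup P_2),
\]
and we say that they form a \emph{triple}, of \emph{type}~I if the minimum is $P_3$ and of \emph{type}~II otherwise. Any two of the coarsenings determine the partition, so two distinct small sets lie in at most one triple. A \emph{face} is the empty set, a singleton subset of $V(Z)$, or a triple. There are thus four types of faces.

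Each $z\in Z$ gives an assignment $V(Z)\to\{0,1\}$, which sends $S$ to $1$ exactly when $z\in S$. We call these assignments, and their restrictions to a face, the \emph{solutions} of the ranking and of that face. With the elements of a face listed in increasing order, its solutions depend only on its type. They are the empty assignment for the empty face, $0$ and $1$ for a singleton, and
\[
100,\ 010,\ 001\quad\text{for type I},\qquad\qquad 101,\ 011,\ 000\quad\text{for type II}.
\]
A \emph{literal} is a condition of the form $u=0$ or $u=1$. By inspection, every nonempty proper subset of the solutions of a face is defined by one literal on an element of that face.

\begin{defn}\label{defn_system}
An \emph{$m$-system} consists of a finite set $V$ of \emph{vertices}, a \emph{level} map $\ell:V\to[m]$, and a finite nonempty family of \emph{blocks}. A block $b$ has a ranking $(Z_b,<)$, called its \emph{shape}, and an identification of $V(Z_b)$ with a set $V_b\subseteq V$ under which $\ell$ is strictly increasing. We require that the sets $V_b$ cover $V$ and that, for distinct blocks $b$ and $b'$, the set $V_b\cap V_{b'}$ is a face of both, of the same type.
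\end{defn}

A family of blocks is a \emph{forest} if it has a \emph{join tree}, that is, a tree on these blocks in which the blocks containing any given vertex form a connected set. A system is \emph{$n$-acyclic} if every family of at most $n$ blocks is contained in a forest.

\subsection{Consistency}

A family of blocks \emph{refutes} a partial assignment $s$ from $V$ to $\{0,1\}$ if no extension of $s$ restricts to a solution of each block in the family.

\begin{lem}\label{lem_short}
If a forest in an $m$-system refutes an assignment $s$ to $j$ vertices, then some at most $4mj$ of its blocks refute $s$.
\end{lem}
\begin{proof}
Give the literal $u=1$ the \emph{height} $\ell(u)$, and the literal $u=0$ the height $2m+1-\ell(u)$. In a block $b$, the literals on $V_b$ correspond bijectively to the nonempty proper subsets of $Z_b$. By (O2), all small sets precede all complements of small sets, and the complements appear in reverse order. By (O1), a strict inclusion between two such subsets therefore gives a strict inequality between their heights.

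We remove the leaves of a join tree one at a time, while maintaining a set $\Lambda$ of literals. Initially, $\Lambda$ describes $s$. Let $b$ be a leaf, and let $\varphi$ be its intersection with its neighbour, or $\varphi=\emptyset$ if $b$ is the last block. The vertices in $V_b\setminus\varphi$ lie in no other remaining block. Let $\Lambda_b$ consist of the literals in $\Lambda$ on these vertices, and let $E\subseteq Z_b$ be the set of points satisfying $\Lambda_b$. Call $b$ \emph{active} if $\Lambda_b\neq\emptyset$. If $E=\emptyset$, we stop. Otherwise, we delete $b$ and remove $\Lambda_b$ from $\Lambda$. If the points of $E$ induce only a proper subset of the solutions of $\varphi$, we also add to $\Lambda$ the literal on $\varphi$ defining that subset. Note that an inactive block does not change $\Lambda$.

Suppose that, after such a step, the remaining blocks and $\Lambda$ have a common solution. Its restriction to $\varphi$ is induced by a point of $E$, which we can use to reassign $V_b\setminus\varphi$. So there was also a common solution before the step. If all blocks were deleted, only literals of $s$ would be left, and it would follow that the forest does not refute $s$. Hence, the process stops with $E=\emptyset$. Every literal in $\Lambda$ is a consequence of $s$ and of the active blocks met so far. Therefore, the active blocks refute $s$.

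To count them, give a literal of height $h$ the weight $4m-h$, which lies between $2m$ and $4m-1$. Each completed active step lowers the total weight of $\Lambda$. This is clear if no literal is added or if $|\Lambda_b|\geq2$. If $|\Lambda_b|=1$, the old literal defines $E$ and the new one defines a superset of $E$. The inclusion is strict because the two literals are on different vertices, so the height increases. The total weight is at most $4mj$ at the start and is positive whenever an active block is met, which proves the bound.
\end{proof}

For $k\in\N$, call an assignment to at most $k$ vertices of an $m$-system \emph{$k$-viable} if it is not refuted by any family of at most $4mk$ blocks. Restrictions of $k$-viable assignments are $k$-viable.

\begin{prop}\label{prop_viable}
In an $8mk$-acyclic $m$-system, the empty assignment is $k$-viable, and every $k$-viable assignment has a $k$-viable extension to every superset of its domain of size at most $k$.
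\end{prop}
\begin{proof}
By Lemma~\ref{lem_short} with $j=0$, no forest refutes the empty assignment. This gives the first claim. Let $s$ be $k$-viable on fewer than $k$ vertices, and suppose that neither of its two extensions to a further vertex is $k$-viable. The two refuting families together have at most $8mk$ blocks and refute $s$. They are contained in a forest, so Lemma~\ref{lem_short} contradicts the viability of $s$. The second claim follows by adding one vertex at a time.
\end{proof}

\subsection{Colourings}

In the next proposition, it is essential that $m$ does not depend on $n$.

\begin{prop}\label{prop_ramsey}
For every finite nonempty set $\mathcal R$ of rankings and every $c\in\N$, there is $m\in\N$ such that, for each $n\geq2$, some $n$-acyclic $m$-system has the following property. Whenever its faces are coloured with $c$ colours, one can assign a colour $\chi(t)$ to each type $t$ so that each ranking in $\mathcal R$ is the shape of a block in which every face has the colour assigned to its type.
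\end{prop}

The proof uses the following theorem. A set of copies of a hypergraph is a \emph{forest of copies} if it can be enumerated so that each copy meets the union of the earlier ones either in at most one vertex, or in an edge that it shares with an earlier copy. Joining each copy to an earlier copy containing this intersection yields a join tree.

\begin{thm}[Reiher and R\"odl]\label{thm_RR}
Let $G$ be a linear uniform hypergraph with linearly ordered vertices, and let $c,n\in\N$. There are an ordered hypergraph $H$ and a set $\mathcal H$ of ordered copies of $G$ in $H$ such that
\begin{enumerate}
\item[$(a)$] for every $c$-colouring of the edges of $H$, some copy in $\mathcal H$ is monochromatic;
\item[$(b)$] for $2\leq j\leq n$, any $j$ copies in $\mathcal H$ can be extended to a forest of copies by adding at most $j-2$ members of $\mathcal H$.
\end{enumerate}
\end{thm}

This is~\cite[Theorem~1.7]{RR}, in the ordered form stated in~\cite[Theorem~3.1]{RRS}. We need it for edges of size $3$ and of size $1$. In the latter case, it is the existence of uniform hypergraphs of large girth and chromatic number, due to Erd\H{o}s and Hajnal~\cite{EH66}. By $(b)$ with $j=2$, two copies meet in at most one vertex or in a common edge.

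The \emph{slot} of a face $\varphi$ in an $m$-system is the pair consisting of its type and the set $\ell(\varphi)\subseteq[m]$. Copies of systems are understood to preserve levels and shapes.

\begin{lem}\label{lem_step}
Let $n\geq2$ and $c\in\N$, let $P$ be a $3n$-acyclic $m$-system, and fix a slot. There is an $n$-acyclic $m$-system $P'$ such that, for every $c$-colouring of its faces, some copy of $P$ in $P'$ has all its faces in this slot of the same colour.
\end{lem}
\begin{proof}
Let $G$ be the hypergraph formed by the faces of $P$ in the given slot and their vertices. If $G$ has at most one edge, take $P'=P$. Otherwise, we first observe that
\begin{equation}\label{eqn_triple}
\text{a block of $P$ containing two vertices of a triple $\psi$ of $P$ has $\psi$ as a face.}
\end{equation}
Indeed, let $b$ be such a block, and let $b'$ be a block having $\psi$ as a face. If $b\neq b'$, then $V_b\cap V_{b'}$ is a triple of both blocks that contains the two vertices. It equals $\psi$, since two vertices lie in at most one triple of $b'$. It also follows that $G$ is linear.

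Order the vertices of $G$ by level, breaking ties arbitrarily, and apply Theorem~\ref{thm_RR}. Each copy in $\mathcal H$ inherits levels from $G$. Two copies give the same levels to the vertices of a common edge, because all edges of $G$ have the same set of levels and the copies are ordered. Two copies meeting in a single vertex may disagree on its level. We therefore replace each vertex $u$ of each copy by the pair $(u,i)$, where $i$ is its level in that copy. Common edges remain common and no new intersections arise, so $(a)$ and $(b)$ still hold.

Extend each copy $\alpha\in\mathcal H$ to a copy $P^\alpha$ of $P$, using new vertices for those outside $G$. Let $P'$ consist of the vertices and blocks of all the $P^\alpha$. The colouring property follows from $(a)$. If blocks from distinct copies $P^\alpha$ and $P^\beta$ share at least two vertices, then these copies meet in a triple from the given slot. By~\eqref{eqn_triple}, this triple is a face of both blocks. Hence, $P'$ is an $m$-system.

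Finally, mark at most $n$ blocks of $P'$. By $(b)$, they lie in a family of at most $2n$ copies $P^\alpha$ whose vertex sets have a join tree $J$. For each edge $\alpha\beta$ of $J$, mark also a block $b_{\alpha\beta}$ of $P^\alpha$ and a block $b_{\beta\alpha}$ of $P^\beta$, both containing all common vertices of the two copies. Each $P^\alpha$ now has at most $3n$ marked blocks, so these extend to a forest in $P^\alpha$ with a join tree $J_\alpha$. Connect the trees $J_\alpha$ by the edges $b_{\alpha\beta}b_{\beta\alpha}$. If a vertex occurs in both $J_\alpha$ and $J_\gamma$, then it lies in every copy on the path from $\alpha$ to $\gamma$ in $J$, and hence in all connecting blocks along that path. So the resulting tree is a join tree, and $P'$ is $n$-acyclic.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_ramsey}]
Let $q$ be the maximum of $|V(Z)|$ over the rankings in $\mathcal R$. By Ramsey's theorem, there is $m$ such that every $c$-colouring of the possible slots $(t,I)$, $I\subseteq[m]$, admits a $q$-element set $I_0\subseteq[m]$ for which the colour of $(t,I)$ with $I\subseteq I_0$ depends only on $t$. Let $p$ be the number of possible slots.

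Let $P_0$ consist of pairwise disjoint blocks, one for each ranking $(Z,<)\in\mathcal R$ and each strictly increasing level map $V(Z)\to[m]$. Its blocks form a forest. Applying Lemma~\ref{lem_step} once for each slot, we obtain $m$-systems $P_1,\dots,P_p$, where $P_j$ is $3^{p-j}n$-acyclic.

Given a colouring of $P_p$, choose successively nested copies of $P_{p-1},\dots,P_0$ as in the lemma. In the last of them, the colour of a face depends only on its slot. This colours the slots, unused slots being coloured arbitrarily. Choose $I_0$ as above. The blocks whose levels lie in $I_0$ have the required property.
\end{proof}

\section{A proof of Theorem~\ref{thm_collapse}}\label{sec_proof_collapse}

If $(iii)$ holds, then $\freeO(\A)\to\B$ by~\eqref{eqn_free}, and Proposition~\ref{prop_BW_to_O} gives $(ii)$. Moreover, $\SDP$ then solves $\PCSP(\A,\B)$ by Proposition~\ref{prop_S_to_O} and~\eqref{eqn_free}. Condition $(iii)$ is decidable because $\freeO(\A)$ is finite and computable from $\A$. Since $(ii)$ trivially implies $(i)$, it remains to prove the following.

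\begin{prop}
If $|A|\leq3$ and $\BW^k$ solves $\PCSP(\A,\B)$, then $\freeO(\A)\to\B$.
\end{prop}
\begin{proof}
We may assume that some relation of $\A$ is nonempty. For $p=(Z,<)\in\sO^{(A)}$, we have $|Z|\leq3$, so $V(Z)$ is itself a face. We call its type the \emph{type} of $p$. The solutions of any face of this type correspond bijectively to the points of $Z$. Let $\dec_p$ send each solution to the corresponding point of $Z\subseteq A$.

Apply Proposition~\ref{prop_ramsey} to $\mathcal R=\bigcup_{R\in\sigma}\sO^{(R^\A)}$, omitting empty relations, with the functions $\sO^{(A)}\to B$ as colours. This gives $m$. Let $P$ be the system obtained for $n=24mk$.

We define a $\sigma$-structure $\X$. Its elements are the pairs $(\varphi,p)$, where $\varphi$ is a face of $P$ and $p\in\sO^{(A)}$ has the same type as $\varphi$. Take $R\in\sigma$ and a block $b$ whose shape $Q=(Z,<)$ belongs to $\sO^{(R^\A)}$. For $i\in[\ar(R)]$, let $p_i=Q_{/\pi_i}$. The order-preserving map $S\mapsto Z\cap\pi_i^{-1}(S)$ takes the small sets of $p_i$ onto a face $\varphi_i$ of $b$ of the same type as $p_i$. We put the tuple
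\begin{equation}\label{eqn_constraint}
\big((\varphi_1,p_1),\dots,(\varphi_{\ar(R)},p_{\ar(R)})\big)
\end{equation}
in $R^\X$. By construction, if $s$ is the solution of $b$ given by $\ba\in Z$, then $\dec_{p_i}(s|_{\varphi_i})=a_i$.

We claim that $\BW^k(\X,\A)=\YES$. For $W\subseteq X$ with $|W|\leq k$, let $U_W$ be the union of the faces occurring in $W$, so $|U_W|\leq3k$. A $3k$-viable assignment $s$ to $U_W$ is compatible with some solution of any given block. In particular, it restricts to a solution of each face occurring in $W$, so it defines a map
\[
W\to A,\qquad(\varphi,p)\mapsto\dec_p(s|_\varphi).
\]
Let $\cF$ be the family of all these maps. If the entries of the tuple~\eqref{eqn_constraint} lie in $W$, choose $\ba\in Z$ whose solution of $b$ is compatible with $s$. Then the tuple is mapped to $\ba\in R^\A$. So $\cF$ consists of partial homomorphisms. It is closed under restrictions. Since $P$ is $(8m\cdot3k)$-acyclic, Proposition~\ref{prop_viable} shows that $\cF$ is nonempty and has the extension property. This proves the claim.

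Consequently, there is a homomorphism $h:\X\to\B$. Colour each face $\varphi$ by the function $p\mapsto h(\varphi,p)$, extended arbitrarily to those $p$ whose type differs from that of $\varphi$. Let $\chi$ be given by Proposition~\ref{prop_ramsey}, and set $g(p)=\chi(t)(p)$, where $t$ is the type of $p$. For $Q\in\sO^{(R^\A)}$, consider the tuple~\eqref{eqn_constraint} of a block of shape $Q$ that is coloured according to $\chi$. We find
\[
\big(g(Q_{/\pi_i})\big)_{i\in[\ar(R)]}=\big(h(\varphi_i,p_i)\big)_{i\in[\ar(R)]}\in R^\B.
\]
Hence, $g$ is a homomorphism from $\freeO(\A)$ to $\B$.
\end{proof}

\begin{rem}\label{rem_general}
For a larger domain, one would have to admit as faces all partitions with up to $|A|$ classes. Two distinct partitions into four classes can have a common coarsening into three classes. The hypergraph $G$ in Lemma~\ref{lem_step} then need not be linear, and Theorem~\ref{thm_RR} does not apply. This is the step that we are unable to generalise. We conjecture that Theorem~\ref{thm_collapse} holds for all finite templates.
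\end{rem}

\section{Tiling templates}\label{sec_tiling}

A \emph{set of tiles} is a finite nonempty set $\Gamma$ with two relations $E_1,E_2\subseteq\Gamma^2$. A \emph{tiling} of a subset of $\Z^2$ is a map $\omega$ from it to $\Gamma$ such that $(\omega(i,j),\omega(i+1,j))\in E_1$ and $(\omega(i,j),\omega(i,j+1))\in E_2$ whenever these values are defined. By compactness, if $\Gamma$ does not tile the plane, then it does not tile $\{0,\dots,t\}^2$ for some $t\in\N$.

\subsection{The construction}

A \emph{weighting} of a finite set $L$ is a vector $w$ from $\Qconv^{(L)}$ or from $\Zaff^{(L)}$. We record which of the two minions it comes from, and say that its \emph{kind} is \emph{convex} or \emph{affine}. For $S\subseteq L$, let $w(S)=\sum_{i\in S}w_i$. If $w(S)\neq0$, the \emph{scale} $\lambda(S)$ is $\lfloor\log_2w(S)\rfloor$ in the convex case, and the exponent of $2$ in the integer $w(S)$ in the affine case. If $w(S)=0$, the scale is undefined. The \emph{profile} of a pair $(S,T)$ of disjoint subsets of $L$ consists of the following data:
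\begin{itemize}
\item the kind of $w$;
\item the symbol $\delta(S,T)$, which is $\lambda(S\cup T)-\lambda(S)$ if this difference is defined and lies in $\{0,1\}$, and is $\bot$ otherwise;
\item in the convex case, whether $w(S)\geq w(T)$;
\item in the affine case, the parity of $w(S)$, and whether $\lambda(S)$ and $\lambda(T)$ are defined and equal.
\end{itemize}
There are finitely many profiles. Note that $\delta(S,\emptyset)=0$ exactly when $w(S)\neq0$.

Let $A=[3]$, and let $B_\Gamma$ be the set of pairs consisting of a profile and a tile. We identify $x\in A^L$ with the pair of disjoint sets $(x^{-1}(1),x^{-1}(2))$. A map $f:A^L\to B_\Gamma$ thus gives each disjoint pair $(S,T)$ a profile, including a symbol $\delta(S,T)$, and a tile $\tau(S,T)$. In this notation, $f_{/\pi}(S,T)=f(\pi^{-1}(S),\pi^{-1}(T))$.

\begin{defn}\label{defn_template}
The structures $\A$ and $\B_\Gamma$ have a binary symbol interpreted as equality, and a symbol $R$ whose coordinates are indexed by $A^9$. The relation $R^\A$ consists of the nine projections $A^9\to A$. The relation $R^{\B_\Gamma}$ consists of the maps $f:A^9\to B_\Gamma$ satisfying the following conditions.
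\begin{enumerate}
\item[(B1)] The profiles given by $f$ are those of some weighting of $[9]$.
\item[(B2)] Let $S,U,T$ be pairwise disjoint with $\delta(T,\emptyset)=0$. If $\delta(S,U)=0$, then
\[\tau(S,T)=\tau(S\cup U,T)\quad\text{and}\quad\tau(T,S)=\tau(T,S\cup U).\]
If $\delta(S,U)=1$, then
\[(\tau(S,T),\tau(S\cup U,T))\in E_1\quad\text{and}\quad(\tau(T,S),\tau(T,S\cup U))\in E_2.\]
\end{enumerate}
\end{defn}

Condition (B1) refers to a fixed finite list that does not depend on $\Gamma$, so $\B_\Gamma$ is computable from $\Gamma$. A map $f:A^L\to B_\Gamma$ is a polymorphism if and only if $f_{/\rho}\in R^{\B_\Gamma}$ for all $\rho:L\to[9]$. The profiles of a weighting of a one-element set, together with a constant tile, give a unary polymorphism: In its minors, no two disjoint sets both have nonzero weight, so (B2) is vacuous. Hence, $(\A,\B_\Gamma)$ is a template.

\begin{prop}\label{prop_tiles}
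If $\Gamma$ tiles the plane, then $\Qconv\to\Pol(\A,\B_\Gamma)$ and $\Zaff\to\Pol(\A,\B_\Gamma)$.
\end{prop}
\begin{proof}
Let $\omega$ be a tiling of $\Z^2$. For a weighting $w$, let $f_w(S,T)$ consist of the profile of $(S,T)$ and the tile $\omega(\lambda(S),\lambda(T))$, or a fixed tile if one of the scales is undefined. Then $(f_w)_{/\pi}=f_{w_{/\pi}}$. For a weighting $w$ of $[9]$, the map $f_w$ satisfies (B1) by definition, and (B2) because $\omega$ is a tiling. So every $f_w$ is a polymorphism, and $w\mapsto f_w$ gives both homomorphisms.
\end{proof}

\subsection{Selecting coordinates}

\begin{prop}\label{prop_select}
Suppose that $\Gamma$ does not tile $\{0,\dots,t\}^2$, and let $C=2\cdot4^t$. One can assign to each polymorphism $f:\A^L\to\B_\Gamma$ a set $I(f)\subseteq L$ of size at most $C$ so that $\pi(I(f))\cap I(f_{/\pi})\neq\emptyset$ for all $f$ and $\pi$.
\end{prop}

Fix such a $t$ and a polymorphism $f:\A^L\to\B_\Gamma$. The profiles given by $f$ need not come from one weighting of $L$, but they have the following \emph{locality} property. For any partition of $L$ into at most nine cells, some weighting of the cells accounts for the profiles of all pairs of disjoint unions of cells. This is (B1) for a suitable minor $f_{/\rho}$; an index $j$ outside the image of $\rho$ has weight zero because $\delta(\{j\},\emptyset)=\delta(\emptyset,\emptyset)=\bot$ in that minor. Similarly, $f$ satisfies (B2). Two pairs of disjoint sets cut $L$ into at most nine cells, so all profiles of $f$ and of its minors have the same kind.

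A \emph{ladder} is a chain $S_0\subseteq\dots\subseteq S_q$ of subsets of $L$ such that each \emph{step} $\delta(S_{j-1},S_j\setminus S_{j-1})$ is $0$ or $1$. Its \emph{top} is $S_q$, and its \emph{rise} is the sum of its steps.

\begin{lem}\label{lem_ladders}
There are no two ladders of rise at least $t$ with disjoint tops.
\end{lem}
\begin{proof}
Suppose that $(S_i)$ and $(T_j)$ are such ladders. Each set $S$ in either of them takes part in a step, so $\delta(S,\emptyset)=0$ by locality. Let $\alpha(i)$ and $\beta(j)$ be the sums of the first $i$ and the first $j$ steps of the two ladders, respectively. By the first part of (B2), the tile $\tau(S_i,T_j)$ depends only on $(\alpha(i),\beta(j))$. By the second part, these tiles form a tiling of a rectangle containing $\{0,\dots,t\}^2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_select}]
\emph{The affine case.} By locality, the parity recorded in the profile of $(S,\emptyset)$ is additive over disjoint unions, and it is odd for $S=L$. Let $I(f)$ be the set of $i\in L$ for which $\{i\}$ is odd. Then $\emptyset\neq I(f_{/\pi})\subseteq\pi(I(f))$, so we only have to bound $|I(f)|$.

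Call two disjoint sets \emph{matched} if their profile says that their scales are defined and equal. By locality, distinct odd singletons are matched. Suppose that we have $3^j$ pairwise disjoint and pairwise matched sets, where $j\geq1$, each of which is the top of a ladder of rise $t-j$. Split them into groups of three. Among any three integers of the form $2^eu$ with the same $e$ and with $u$ odd, there are two whose odd parts agree modulo $4$, and the exponent of $2$ in their sum is exactly $e+1$. By locality, each group thus contains sets $S,T$ with $\delta(S,T)=1$, and $S\cup T$ is the top of a ladder of rise $t-j+1$. If $S',T'$ are chosen from another group, locality applied to the partition generated by $S,T,S',T'$ shows that $S\cup T$ and $S'\cup T'$ are matched. We have passed from $j$ to $j-1$.

Starting from $j=t$, we see that any $3^t$ elements of $I(f)$ contain the top of a ladder of rise $t$. Lemma~\ref{lem_ladders} gives $|I(f)|<2\cdot3^t\leq C$.

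\smallskip
\emph{The convex case.} For arbitrary $S,T\subseteq L$, write $S\succeq T$ if the profile of $(S\setminus T,T\setminus S)$ says that the first set weighs at least as much as the second. For an actual weighting $w$, this means that $w(S)\geq w(T)$. Three sets cut $L$ into at most eight cells, so $\succeq$ is a total preorder extending $\supseteq$. Let $\succ$ be its strict part. Each of the following facts is true for convex weightings and involves at most nine cells, so it is true for $f$.
\begin{enumerate}
\item[$(a)$] $L\succ\emptyset$. For disjoint $S,T$, we have $S\cup T\succ S$ if and only if $T\succ\emptyset$.
\item[$(b)$] For disjoint $S,T$, if $S\succ\emptyset$ and $S\succeq T$, then $\delta(S,T)\in\{0,1\}$.
\item[$(c)$] For pairwise disjoint $S,T,U$, if $\delta(S,T)=0$, then $S\succeq T$. If also $\delta(S\cup T,U)=0$, then $\delta(S,T\cup U)=0$.
\item[$(d)$] Let $W'\subseteq W$ and $W'\succeq W\setminus W'$. If $W\succeq U\cup U'$ for disjoint $U,U'$, then $W'\succeq U$ or $W'\succeq U'$.
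\end{enumerate}
By $(a)$ and induction, every set $W\succ\emptyset$ contains an element $x$ with $\{x\}\succ\emptyset$.

Let $I(f)$ be the set of $i\in L$ for which there are no pairwise disjoint sets $U_1,\dots,U_C$ with $U_j\succeq\{i\}$ for all $j$. If $I(f)$ had $C$ distinct elements, their singletons would violate this condition for the $\succeq$-least of them. Hence, $|I(f)|<C$. If $U\succeq\{\pi(i)\}$ with respect to $f_{/\pi}$, then $\pi^{-1}(U)\succeq\pi^{-1}(\pi(i))\succeq\{i\}$ with respect to $f$. Hence, $\pi(I(f))\subseteq I(f_{/\pi})$. It remains to show that $I(f)\neq\emptyset$.

Let $\{i\}$ be a $\succeq$-greatest singleton, so $\{i\}\succ\emptyset$. Call a set $W$ \emph{$n$-large} if $W\succeq U_1\cup\dots\cup U_n$ for some pairwise disjoint sets $U_j\succeq\{i\}$. By $(a)$ and the choice of $i$, no singleton is $2$-large. If $i\notin I(f)$, there are two disjoint $4^t$-large sets. By Lemma~\ref{lem_ladders}, it therefore suffices to prove that every $4^t$-large set $W$ is the top of a ladder of rise at least $t$.

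List the elements of $W$ as $x_0,\dots,x_q$ with $\{x_0\}\succeq\dots\succeq\{x_q\}$, and let $S_j=\{x_0,\dots,x_j\}$. We have $\{x_0\}\succ\emptyset$, so these sets form a ladder by $(b)$. Let $s$ be its rise. The ladder splits into $s$ steps equal to $1$ and $s+1$ possibly empty runs of steps equal to $0$. The endpoints of these pieces form a chain
\[
\{x_0\}=W_0\subseteq W_1\subseteq\dots\subseteq W_{2s+1}=W\qquad\text{with}\qquad W_{j-1}\succeq W_j\setminus W_{j-1}.
\]
Here, the comparison follows from $(c)$ for a run, and from the order of the elements for a single step. By $(d)$, if $W_j$ is $2n$-large, then $W_{j-1}$ is $n$-large. If $s<t$, then $2s+1\leq 2t-1$, so $\{x_0\}$ is $2$-large. This is a contradiction, and hence $s\geq t$.
\end{proof}

\section{A proof of Theorem~\ref{thm_tiling}}\label{sec_proof_tiling}

Part $(i)$ follows from Proposition~\ref{prop_tiles} and~\eqref{eqn_free}. For part $(ii)$, we use the reduction of Barto and Kozik~\cite{BK22} and check that it preserves acceptance by the hierarchies. Given structures $\Y,\D$ and a set $W\subseteq Y$, let $S_W$ be the set of partial homomorphisms from $\Y$ to $\D$ with domain $W$.

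\begin{thm}[{\cite[Theorem~1]{BK22}}]\label{thm_gap}
For every finite structure $\D$ with relations of arity at most $3$ and every $C\in\N$, there are $k_0\geq k_1\geq3$ with the following property. Let $|Y|\geq k_0$, and suppose that a set $I_W\subseteq S_W$ of size at most $C$ is given for each $W\subseteq Y$ of size $k_0$ or $k_1$. If some member of $I_{W_0}$ restricts to a member of $I_{W_1}$ whenever $W_1\subseteq W_0$, $|W_0|=k_0$, and $|W_1|=k_1$, then $\Y\to\D$.
\end{thm}

Suppose that $\Gamma$ does not tile the plane, and take $C$ from Proposition~\ref{prop_select}. Fix $\D,k_0,k_1$ as in Theorem~\ref{thm_gap}. Let $\Y$ satisfy $|Y|\geq k_0$, and $S_W\neq\emptyset$ for all $W$ of size $k_0$ or $k_1$. Define $\X(\Y)$ as the disjoint union of the powers $\A^{S_W}$ over these sets $W$, whose elements we write as $(W,x)$ with $x:S_W\to A$, together with the following constraints. For $W_1\subseteq W_0$ as in the theorem, with restriction map $\rho:S_{W_0}\to S_{W_1}$, and for each $x:S_{W_1}\to A$, we impose an equality constraint between $(W_1,x)$ and $(W_0,x\circ\rho)$.

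\begin{lem}\label{lem_reduction}
The structure $\X=\X(\Y)$ has the following properties.
\begin{enumerate}
\item[$(a)$] If $\Y\to\D$, then $\X\to\A$.
\item[$(b)$] If $\X\to\B_\Gamma$, then $\Y\to\D$.
\item[$(c)$] Let $\sM\in\{\sS,\MBA\}$ and $k\in\N$. If $\Test_\sM^{kk_0}(\Y,\D)=\YES$, then $\Test_\sM^k(\X,\A)=\YES$.
\end{enumerate}
\end{lem}
\begin{proof}
$(a)$ Given a homomorphism $s:\Y\to\D$, map $(W,x)$ to $x(s|_W)$.

$(b)$ A homomorphism $\X\to\B_\Gamma$ restricts to a polymorphism $f_W$ on each power $\A^{S_W}$. The equality constraints say that $f_{W_1}=(f_{W_0})_{/\rho}$. Hence, the sets $I_W=I(f_W)$ from Proposition~\ref{prop_select} satisfy the hypothesis of Theorem~\ref{thm_gap}.

$(c)$ Let $K=kk_0$, and let $\zeta$ witness that $\Test^K_\sM$ accepts $\Y$. Both minions are conic in the sense of~\cite{CZ}. By~\cite[Lemma~33 and Proposition~43]{CZ}, for $\mathbf y\in Y^K$, the row of $\zeta(\mathbf y)$ indexed by $\mathbf d\in D^K$ is zero unless $y_j\mapsto d_j$ is a well-defined partial homomorphism. By~\cite[Proposition~37]{CZ}, $\zeta$ commutes with projections of tuples. For a nonempty set $\Omega\subseteq Y$ of size at most $K$, take a tuple $\mathbf y$ with set of entries $\Omega$, and keep only the rows of $\zeta(\mathbf y)$ corresponding to $S_\Omega$. This gives an element $M_\Omega\in\sM^{(S_\Omega)}$, independent of the choice of $\mathbf y$, such that
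\begin{equation}\label{eqn_restrict}
M_{\Omega'}\text{ is the minor of $M_\Omega$ under restriction whenever }\emptyset\neq\Omega'\subseteq\Omega.
\end{equation}

For a tuple $\bx=((W_1,x_1),\dots,(W_j,x_j))$ of elements of $X$, let $\Omega(\bx)=W_1\cup\dots\cup W_j$, and define
\[
e_\bx:S_{\Omega(\bx)}\to A^j,\qquad s\mapsto\big(x_1(s|_{W_1}),\dots,x_j(s|_{W_j})\big).
\]
For $\bx\in X^k$, set $\xi(\bx)=(M_{\Omega(\bx)})_{/e_\bx}$. Now let $\bx$ belong to a relation of $\X$, possibly the added full $k$-ary one. Then $|\Omega(\bx)|\leq K$, and $e_\bx$ takes its values in the corresponding relation of $\A$. Let $Q$ be the minor of $M_{\Omega(\bx)}$ under $e_\bx$, viewed as a map into that relation. For a $k$-tuple $\bi$ of indices, $\pi_\bi\circ e_\bx$ is restriction to $\Omega(\bx_\bi)$ followed by $e_{\bx_\bi}$. By~\eqref{eqn_restrict}, we get $Q_{/\pi_\bi}=\xi(\bx_\bi)$, which is~\eqref{eqn_level}.
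\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_tiling}$(ii)$]
Let $\D$ be the triangle. Given a graph $\Y$, padded with isolated vertices so that $|Y|\geq k_0$, we can compute $\X(\Y)$ in polynomial time, unless some $S_W$ is empty. In that case, $\Y$ is not $3$-colourable, and we output a single element carrying an $R$-constraint. This structure does not map to $\B_\Gamma$, because (B1) forces $\delta([9],\emptyset)\neq\delta(\emptyset,\emptyset)$. By parts $(a)$ and $(b)$ of Lemma~\ref{lem_reduction}, we have reduced $3$-colouring to $\PCSP(\A,\B_\Gamma)$, which is therefore NP-hard.

For the hierarchies, we use two known lower bounds. For every $K$, the test $\BA^K$ for $3$-colouring accepts some graph that is not $3$-colourable~\cite{CZ25}, and $\SoS^K$ accepts some unsatisfiable system of linear equations modulo $2$ with three variables per equation~\cite{Gri01,Sch08}. Fix $k\geq3^9$ and $\sM\in\{\MBA,\sS\}$, and let $\D$ be the corresponding one of these two templates. Choose $\Y\not\to\D$ accepted by $\Test^{kk_0}_\sM$. The matrices $M_\Omega$ in the proof of Lemma~\ref{lem_reduction} are nonzero, so $S_\Omega\neq\emptyset$ whenever $1\leq|\Omega|\leq kk_0$. In particular, $|Y|>k_0$ and $\X(\Y)$ is defined. By the lemma, $\Test^k_\sM$ accepts $\X(\Y)$, although $\X(\Y)\not\to\B_\Gamma$.

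Thus, neither $\BA^k$ nor $\SoS^k$ solves $\PCSP(\A,\B_\Gamma)$. The comparisons in Section~\ref{sec_prelims} extend this conclusion to smaller $k$, and to $\BW^k$, $\SA^k$, and $\AIP^k$.
\end{proof}

\end{document}
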